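\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{innerrep}{Theorem}
\newenvironment{thmrep}[1]
  {\renewcommand\theinnerrep{#1}\innerrep}{\endinnerrep}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PML}{\mathcal{PML}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}

\title{On the uncomputable growth of finite covers of $3$-manifolds}
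\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number of distinct covers of degree at most $n$ of a closed hyperbolic $3$-manifold eventually lies between two positive powers of $n!$. We prove that no algorithm computes the exponent, even up to a bounded error. We also prove that it is undecidable whether a closed hyperbolic $3$-manifold has a finite cover with a larger ratio of first Betti number to volume. The proofs rest on a construction which makes the covers of a hyperbolic $3$-manifold imitate the finite actions of an arbitrary finitely presented group.
\end{abstract}

\maketitle

\section{Introduction}

For a finitely generated group $G$, let $s_n(G)$ count its subgroups of index $n$ and let $h_n(G)$ count its homomorphisms to the symmetric group $\sym_n$. For a compact manifold $M$, let $e_n(M)$ count its connected $n$-sheeted covers up to homeomorphism.

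When $G$ has many subgroups, the first quantity to determine is the limit of $\log s_n(G)/(n\log n)$. It equals $-\chi(G)$ for free groups \cite{Dixon}, for surface groups by work of M\"uller and Puchta \cite{MP}, and for all Fuchsian groups by work of Liebeck and Shalev \cite{LSh}. For a right-angled Artin group, Baik, Petri and Raimbault \cite{BPR} showed that it is one less than the independence number of the defining graph. Baker and Petri \cite{BP} treated torus knot groups, and the book \cite{LSe} describes the wider subject. In all of these examples the limit can be read off from a presentation.

The case which motivated \cite{BPR} is that of a hyperbolic $3$-manifold $M$. Since the limit is not known to exist in general, we put
\[
\alpha^-(M)=\liminf_{n\to\infty}\frac{\log e_n(M)}{n\log n},\qquad
\alpha^+(M)=\limsup_{n\to\infty}\frac{\log e_n(M)}{n\log n}.
\]
For closed hyperbolic $M$, replacing $e_n(M)$ by $s_n(\pi_1M)$ does not change these numbers (Lemma~\ref{lem:mostow}). Friedl, Park, Petri, Raimbault and Ray \cite{FPPRR} observed that $\alpha^+(M)>0$, as a consequence of Agol's theorem \cite{Agol} and the counting arguments of \cite{BGLM,BGLS}. They pointed out that the geometry of $M$ was not known to control the exponent, and they asked what geometric information the sequence $e_n(M)$ carries. The problem of expressing the exponent through known invariants is also raised in \cite{BPR}.

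Our main result is that this problem has no effective solution.

\begin{maintheorem}
There is an algorithm which, given a Turing machine $T$ and $k\in\NN$, returns a closed orientable hyperbolic $3$-manifold $M$ and an integer $c$ such that:
\begin{enumerate}
\item if $T$ does not halt, then $\alpha^+(M)\le c$;
\item if $T$ halts, then $\alpha^-(M)\ge c+k$.
\end{enumerate}
In particular, no algorithm computes $\alpha^+$ or $\alpha^-$ for closed hyperbolic $3$-manifolds, even up to a bounded additive error.
\end{maintheorem}

So there is no computable formula for the growth rate in terms of volume, systole, homology or other computable invariants. Nor is there a general procedure producing upper bounds which converge to it. If $T$ searches for a contradiction in ZFC, and ZFC is consistent, we get a specific manifold for which $\alpha^+(M)\le c$ is true while even $\alpha^-(M)<c+k$ is unprovable in ZFC.

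For arbitrary finitely presented groups, undecidability of this kind is to be expected: Bridson and Wilton \cite{BW} showed that one cannot decide whether there is any proper subgroup of finite index. In dimension three, by contrast, the word, conjugacy, membership and homeomorphism problems are all solvable \cite{AFW}. The closest earlier result on counting covers of $3$-manifolds that we know is due to Kuperberg and Samperton \cite{KS}. They proved that counting regular covers with a fixed non-abelian simple deck group is $\#\mathsf P$-complete.

Our source of undecidability is the theorem of Bowen, Chapman and Vidick \cite{BCV}. It strengthens $\mathsf{MIP}^*=\mathsf{RE}$ \cite{JNVWY} and was used in \cite{BCLV} to refute the Aldous--Lyons conjecture. We use it as a black box. Our contribution is a way of carrying finite actions of arbitrary groups into dimension three. Stating it requires a count of approximate actions.

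\begin{definition}
For $\pi\in\sym_n$, let $|\pi|$ be the number of points moved by $\pi$. Let $P=\langle S\mid R\rangle$ be a finite presentation. An \emph{assignment} is a homomorphism $\sigma\colon F(S)\to\sym_n$ from the free group on $S$, and its \emph{defect} is $\df_P(\sigma)=\sum_{r\in R}|\sigma(r)|$. For $\kappa\ge0$ we set
\[
h_n(P,\kappa)=\sum_{\sigma\colon F(S)\to\sym_n} n^{-\kappa\df_P(\sigma)}.
\]
\end{definition}

If $P$ presents $G$ and $n$ is fixed, then $h_n(P,\kappa)$ decreases to $h_n(G)$ as $\kappa\to\infty$. The next theorem plays the role, for counting covers, that the Rips construction \cite{Rips} plays for hyperbolic groups.

\begin{thmrep}{\ref{thm:universal}}
There is an algorithm which, given a finite presentation $P$ of a group $G$, a number $\kappa\in\NN$ and a rational $\eps>0$, returns a closed orientable hyperbolic $3$-manifold $M$ and an integer $c$ such that, for all large $n$,
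\[
n^{(c-\eps)n}\,h_n(G)\ \le\ e_n(M)\ \le\ n^{(c+\eps)n}\,h_n(P,\kappa).
\]
\end{thmrep}

A linear version of the construction gives an undecidable question which involves no limits.

\begin{thmrep}{\ref{thm:betti}}
There is an algorithm which, given a Turing machine $T$ and $k\in\NN$, returns a closed orientable hyperbolic $3$-manifold $M$ such that:
\begin{enumerate}
\item if $T$ does not halt, then every cover $\widehat M$ of finite degree $n$ has $b_1(\widehat M)\le n\,b_1(M)$;
\item if $T$ halts, then some cover $\widehat M$ of finite degree $n$ has $b_1(\widehat M)> n\,(b_1(M)+k)$.
\end{enumerate}
\end{thmrep}

Thus one cannot decide whether the ratio $b_1/\vol$ of a closed hyperbolic $3$-manifold can be increased by passing to a finite cover. When it can, the least degree needed is not bounded by any computable function of the number of tetrahedra in a triangulation.

\subsection{Questions}

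The following are not settled by our methods.
\begin{enumerate}
\item Is there a single $3$-manifold $M$ for which $\alpha^+(M)$ is not a computable real number?
\item The integer $c$ in the Main Theorem is much larger than $k$. Can $\alpha^+(M)$ be computed up to a bounded factor?
\item Is $\alpha^+$ computable for knot complements in $S^3$, or for arithmetic manifolds?
\item Does $\alpha^-(M)=\alpha^+(M)$ always hold?
\end{enumerate}

\subsection{Structure of the proof}

In Section~\ref{sec:groups} we deduce from \cite{BCV} a version of the Main Theorem for finitely presented groups, in which the upper bound also holds for approximate actions. Section~\ref{sec:prelim} contains two general lemmas.

Every finitely presented group is obtained from the group of a link exterior by killing all of its boundary tori. Dehn filling kills only one slope on each torus, and we replace it by a statistical device. In Section~\ref{sec:graph} we build graph manifolds with torus boundary for which a cover is penalised, by as large a power of $n$ as we wish, for each sheet on which the boundary acts non-trivially. In Section~\ref{sec:closed} we glue these to the link exterior.

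The resulting manifold is not hyperbolic. In Section~\ref{sec:hyperbolic} we drill out two arcs, attach many handlebodies which penalise branching along the arcs, and close the manifold up by a complicated gluing that preserves a large quotient of its group. Section~\ref{sec:betti} repeats these steps for Betti numbers.

\subsection{Conventions}

Manifolds and their covers are compact, connected and orientable, and algorithms handle $3$-manifolds as triangulations. Permutations act on the left. When an assignment $\sigma$ is understood, we write $w$ for $\sigma(w)$. We write $a_n\preceq b_n$ if $a_n\le C^nb_n$, where $C$ depends neither on $n$ nor on any permutations that are being held fixed.

\section{Finitely presented groups}\label{sec:groups}

\subsection{Counting permutations}

The function $|\cdot|$ is subadditive and invariant under inversion and conjugation. Let $\cyc(\pi)$ be the number of cycles of $\pi$, fixed points included.

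\begin{lemma}\label{lem:basic}
The following hold in $\sym_n$.
\begin{enumerate}
\item At most $2^nn^d$ permutations move at most $d$ points.
\item At most $2^nn^{n-j}$ permutations have exactly $j$ cycles.
\item The centraliser of $\pi$ has at most $n^{\cyc(\pi)}$ elements.
\item $\frac12|\pi|\le n-\cyc(\pi)\le\frac12(|\pi|+|\pi^2|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose the support first. For (2), mark one point in each cycle; the marked set and the values at the unmarked points determine the permutation. For (3), an element of the centraliser is determined by its values at the marked points. Part (4) is checked one cycle at a time.
\end{proof}

There are at most $2^n$ conjugacy classes in $\sym_n$. When proving an estimate with $\preceq$, we may therefore fix boundedly many conjugacy classes, as well as boundedly many integers of size $O(n)$.

\subsection{Games}

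A \emph{game} consists of a finite set $\mathcal X$, a finite elementary abelian $2$-group $A_x$ for each $x\in\mathcal X$, a rational probability distribution $\omega$ on $\mathcal X\times\mathcal X$, and numbers $D(x,y,\chi,\chi')\in\{0,1\}$, where $\chi$ and $\chi'$ are characters of $A_x$ and $A_y$. A \emph{strategy} is a family of unitary representations of the groups $A_x$ on one non-zero finite-dimensional Hilbert space. Its \emph{value} is
\[
\val=\sum_{x,y,\chi,\chi'}\omega(x,y)\,D(x,y,\chi,\chi')\,\tr\big(p^x_\chi\, p^y_{\chi'}\big),
\]
where $p^x_\chi$ is the projection onto the $\chi$-eigenspace of $A_x$ and $\tr$ is the normalised trace. We need the following part of \cite[Theorem 1.1]{BCV}.

\begin{theorem}[Bowen--Chapman--Vidick]\label{thm:BCV}
There is an algorithm which turns a Turing machine $T$ into a game with the following properties. If $T$ does not halt, every strategy has value at most $1/2$. If $T$ halts, there is a strategy of value $1$ by signed permutation matrices in which $A_x$ commutes with $A_y$ whenever $\omega(x,y)>0$.
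\end{theorem}

The next lemma is a variant of the passage from games to subgroup tests in \cite{BCLV}.

\begin{lemma}\label{lem:test}
From $T$ one can compute a finite presentation $P_0$. From $T$ and $q\in\NN$ one can then compute $\kappa_0\in\NN$ and two finite families of words $(w_i)_{i\in I_+}$ and $(w_i)_{i\in I_-}$, whose squares are relators of $P_0$, such that the function
\[
\Phi(\sigma)=\sum_{i\in I_+}|w_i|-\sum_{i\in I_-}|w_i|
\]
has the following properties.
\begin{enumerate}
\item If $T$ does not halt, then $\Phi(\sigma)\le\kappa_0\df_{P_0}(\sigma)$ for all assignments $\sigma$.
\item If $T$ halts, then for some $n\ge1$ there is an assignment of defect $0$ with $\Phi(\sigma)\ge qn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the game of Theorem~\ref{thm:BCV}. Expanding the projections gives $\val=\sum_u \beta_u\tr(u)$. Here the $\beta_u$ are rational, and $u$ runs over the products $gg'$ with $g\in A_x$, $g'\in A_y$ and $\omega(x,y)>0$.

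The generators of $P_0$ are a letter $J$ and a basis of each $A_x$. Its relators are the standard relators of each finite group $B_x=\langle J\mid J^2\rangle\times A_x$, together with all $u^2$ and $(Ju)^2$. Choose an even integer $Q\ge2q$ such that all $Q\beta_u$ are integers, and put
\[
\Phi=Q\Big(\sum_u \beta_u\big(|Ju|-|u|\big)-\tfrac12|J|\Big).
\]
This has the required form once each word is repeated according to its coefficient.

Call an assignment \emph{exact} if it restricts to an action of every $B_x$. In that case the groups $A_x$ preserve the $(-1)$-eigenspace of $J$ in $\CC^n$. This space has dimension $|J|/2$, and the unnormalised trace of $u$ on it is $(|Ju|-|u|)/2$. So either $J$ acts trivially and $\Phi=0$, or the eigenspace carries a strategy and
\[
\Phi=Q\,|J|\,(\val-\tfrac12).
\]
If $T$ halts, let the signed permutation matrices act on the basis vectors and their negatives, with $J=-1$. This assignment has defect $0$ and $\Phi=Qn/2$, which proves (2).

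If $T$ does not halt, then $\Phi\le0$ on exact assignments. It remains to show that an assignment of defect $d$ can be made exact by changing $O(d)$ values of the generators, with a computable constant, since this changes $\Phi$ by $O(d)$. We use the usual stability argument for finite groups \cite{GR}. First redefine $J$ to be the identity on the support of $J^2$. Now $J^2=1$, and the defect is still $O(d)$. For each $x$, consider the kernel of the map to $B_x$ from the free group on its generators. This kernel is generated by finitely many products of conjugates of relators, so the set of points that it moves has size $O(d)$. The set is invariant under the generators of $B_x$, because the kernel is normal. Redefining the generators of $A_x$ to be the identity on it gives an exact assignment.
\end{proof}

\subsection{Groups with uncomputable growth}

\begin{proposition}\label{prop:groups}
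From $T$ and $k\in\NN$ one can compute a finite presentation $P$ of a group $G$ and numbers $c,\kappa\in\NN$ with the following properties. If $T$ does not halt, then $h_n(P,\kappa)\preceq n^{cn}$. If $T$ halts, then $n^{(c+k)n}\preceq h_n(G)$.
\end{proposition}

\begin{proof}
Let $r$ be the number of generators of $P_0$, and apply Lemma~\ref{lem:test} with $q=4(r+k)$. To obtain $P$, add to $P_0$ one generator $y_i$ and one relator $\rho_i$ for each index $i$, where
\[
\rho_i=(w_iy_i)w_i(w_iy_i)^{-1}y_i^{-1}\quad(i\in I_+),\qquad \rho_i=[y_i,w_i]\quad(i\in I_-).
\]
Put $c=r+|I_-|$ and $\kappa=\kappa_0+|I_+|+1$.

Fix an assignment for $P_0$. If $i\in I_+$, then $\rho_iy_i$ is conjugate to $w_i$. If $i\in I_-$, then $\rho_i$ determines $y_i$ up to the centraliser of $w_i$. So Lemma~\ref{lem:basic} gives
\[
\sum_{y_i}n^{-|\rho_i|}\preceq n^{(|w_i|+|w_i^2|)/2}\quad(i\in I_+),\qquad
\sum_{y_i}n^{-|\rho_i|}\preceq n^{n-|w_i|/2}\quad(i\in I_-).
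\]
Multiplying these estimates and summing over the assignments $\sigma$ for $P_0$, we get
\[
h_n(P,\kappa)\preceq\sum_\sigma n^{|I_-|n+\Phi(\sigma)/2-\kappa_0\df_{P_0}(\sigma)}.
\]
If $T$ does not halt, each of the $(n!)^r$ terms is at most $n^{|I_-|n}$, as required.

Suppose that $T$ halts, and let $m$ be the degree of the action in Lemma~\ref{lem:test}(2). On $n$ points, take $\lfloor n/2m\rfloor$ copies of this action and fix the remaining points. Then $\Phi\ge2(r+k)n-O(1)$. Each $w_i$ is a product of $j_i=|w_i|/2\le n/4$ disjoint transpositions.

For $i\in I_-$ there are at least $j_i!\,(n-2j_i)!$ choices of $y_i$. For $i\in I_+$ the relation reads $w_iy_iw_i=y_iw_iy_i$. Assign distinct fixed points $z$ of $w_i$ to its transpositions $(x\ x')$, where $x<x'$, and let $y_i$ be the product of the transpositions $(x'\ z)$. This gives at least $j_i!$ solutions. Since $j!\ge e^{-n}n^j$ for every $j$, we conclude that $n^{(c+k)n}\preceq n^{|I_-|n+\Phi/2}\preceq h_n(G)$.
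\end{proof}

\section{Preliminaries}\label{sec:prelim}

Recall that $(n-1)!\,s_n(G)$ is the number of transitive actions of $G$ on $\{1,\dots,n\}$. The following crude comparison between covers and subgroups is enough for us; see \cite{BGLM,BGLS} for finer ones.

\begin{lemma}\label{lem:mostow}
If $M$ is a closed hyperbolic $3$-manifold, then $e_n(M)\le s_n(\pi_1M)\preceq e_n(M)$.
\end{lemma}

\begin{proof}
The first inequality is clear. For the second, fix a cover $\widehat M$ of degree $n$. By Mostow rigidity, a subgroup whose cover is homeomorphic to $\widehat M$ is conjugate to the image of $\pi_1\widehat M$ under some local isometry $\widehat M\to M$. Choose $\eps$ with $3\eps$ smaller than the injectivity radius of $M$, and partition $M$ into finitely many sets of diameter at most $\eps$. A maximal $\eps$-separated subset of $\widehat M$ has $O(n)$ points. If two local isometries send each of these points to the same member of the partition, then they are uniformly $3\eps$-close and hence homotopic. So only exponentially many conjugacy classes of subgroups arise, and each has at most $n$ members.
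\end{proof}

Let $P=\langle S\mid R\rangle$ and $P'=\langle S'\mid R'\rangle$ present isomorphic groups. A \emph{comparison of length $L$} consists of homomorphisms $\phi\colon F(S)\to F(S')$ and $\psi\colon F(S')\to F(S)$, together with expressions for the words
\[
\phi(r)\quad(r\in R),\qquad s^{-1}\phi\psi(s)\quad(s\in S')
\]
as products of conjugates of elements of $R'$ and their inverses, with at most $L$ factors in total. Every isomorphism comes from a comparison, and a comparison can be found by exhaustive search.

\begin{lemma}\label{lem:change}
Given a comparison of length $L$, we have $h_n(P',L(\kappa+1))\preceq h_n(P,\kappa)$.
\end{lemma}

\begin{proof}
Let $\sigma'$ be an assignment for $P'$ of defect $d$, and put $\sigma=\sigma'\phi$. Then $\df_P(\sigma)\le Ld$ and $\sum_{s\in S'}|\sigma'(s)^{-1}\sigma(\psi(s))|\le Ld$. By Lemma~\ref{lem:basic}(1), the number of $\sigma'$ with given $\sigma$ and $d$ is $\preceq n^{Ld}$. Their total weight is therefore $\preceq n^{-L\kappa d}\le n^{-\kappa\df_P(\sigma)}$.
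\end{proof}

\section{Graph manifolds}\label{sec:graph}

\begin{definition}
Let $a,b>0$. An \emph{$(a,b)$-clamp of rank $\ell\ge1$} consists of a $3$-manifold $W$ bounded by a torus, a finite presentation $P_W$ of $\pi_1W$, words $\mu,\lambda$ representing a basis of $\pi_1(\partial W)$, and a number $\kappa_W$, such that:
\begin{enumerate}
\item some epimorphism from $\pi_1W$ to the free group $F_\ell$ kills $\mu$ and $\lambda$;
\item $\sum_\sigma n^{a|\mu|+b|\lambda|-\kappa_W\df_{P_W}(\sigma)}\preceq n^{\ell n}$, where the sum is over all assignments for $P_W$.
\end{enumerate}
\end{definition}

The actions that factor through $F_\ell$ already contribute $(n!)^\ell$ to this sum. Condition (2) says that actions which are non-trivial on the boundary are much rarer. This section is devoted to the existence of clamps.

\begin{proposition}\label{prop:clamp}
Given $a\in\NN$, one can construct an $(a,a)$-clamp.
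\end{proposition}

\subsection{A first clamp}

We begin by measuring the cost of making two permutations commute where their supports overlap.

\begin{lemma}\label{lem:commute}
Fix $f,f'\in\sym_n$. For $t\in\sym_n$ put $g=tf't^{-1}$, and call a point $x$ \emph{tight} if $fx\ne x$, $gx\ne x$ and $fgx=gfx$. The number of $t$ with at least $q$ tight points is at most $3^nn^{n-q/7}$.
\end{lemma}

\begin{proof}
Join two distinct points if one is sent to the other by $f$, $g$ or $gf$. This graph has degree at most $6$, so there is a set $A$ of at least $q/7$ tight points, no two of which are joined. Put $A_0=\{x\in A: gfx=x\}$ and $u=t^{-1}$, so that $ug=f'u$. It suffices to show that $A$, $A_0$ and the values of $u$ outside $A$ determine $u$.

Let $x\in A$. Then $fx$ and $gx$ lie outside $A$. If $x\in A_0$, then $u(x)=u(gfx)=f'u(fx)$. Otherwise $gfx$ also lies outside $A$, and we recognise it as the point at which $u$ takes the value $f'u(fx)$. This tells us $gx=f^{-1}gfx$, and then $u(x)=f'^{-1}u(gx)$.
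\end{proof}

\begin{lemma}\label{lem:first}
There is a $(\frac1{56},\frac1{56})$-clamp.
\end{lemma}

\begin{proof}
We plumb along the complete graph with vertices $0,1,\dots,m$, where $m=32$. For each vertex $v$ take the product of a circle and a planar surface, with one boundary torus for each $u\ne v$. When $v=0$, include one additional boundary torus. Let $f_v$ be the class of the circle, and let $g_{vu}$ be the boundary curve of the planar surface corresponding to $u$. For $v\ge1$, multiply one of these curves by $f_v$, so that $\prod_{u\ne v}g_{vu}=f_v$.

Orient the pieces so that all the bases $(g_{vu},f_v)$ are positive, and take their connected sum. For each $v<u$, glue the two corresponding tori by identifying $f_u$ with $g_{vu}$ and $g_{uv}$ with $f_v$. These gluings reverse orientation, so the result $W$ is orientable. Its group has generators $f_v$ and $t_{vu}=t_{uv}^{-1}$. Writing $g_{vu}=t_{vu}f_ut_{vu}^{-1}$, the relators are
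\[
r_{vu}=[f_v,g_{vu}]\quad(v<u),\qquad r_v=f_v^{-1}\prod_{u\ne v}g_{vu}\quad(v\ge1).
\]
The remaining torus has basis $\mu=f_0$, $\lambda=\prod_{u\ge1}g_{0u}$. Killing all the $f_v$ leaves a free group of rank $\ell=\binom{m+1}2$, which gives condition (1).

Consider an assignment of defect $\Delta$. Let $d_{vu}$ be the number of points moved by both $f_v$ and $g_{vu}$. Conjugation by $t_{vu}$ shows that $d_{vu}=d_{uv}$. Put $d=\sum_{v<u}d_{vu}$ and $H=\sum_{v\ge1}|f_v|$. If $v\ge1$, a point moved by $f_v$ is moved by $r_v$ or by some $g_{vu}$. Moreover $|\lambda|\le H$, and the relator $r_1$ shows that $|f_0|=|g_{10}|\le H+\Delta$. Hence
\begin{equation}\label{eq:H}
H\le2d+\Delta,\qquad|\mu|+|\lambda|\le2H+\Delta.
\end{equation}

Now fix the conjugacy classes of the $f_v$ and all the numbers $d_{vu}$, $|r_{vu}|$ and $|r_v|$. We count the assignments with these data. Choose an ordering $v_1,\dots,v_m$ of $\{1,\dots,m\}$ and put $v_{m+1}=0$. This defines a path through all the vertices.
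\begin{itemize}
\item First choose each $f_v$ in its conjugacy class.
\item Next choose $t_{vu}$ for each edge $v<u$ off the path. There must be at least $d_{vu}-|r_{vu}|$ tight points, so by Lemma~\ref{lem:commute} the number of choices is $\preceq n^{n-d_{vu}/7+|r_{vu}|}$.
\item Finally, for $i=1,\dots,m$ in turn, choose the permutation $r_{v_i}$, in $\preceq n^{|r_{v_i}|}$ ways. All the factors of $r_{v_i}$ except $g_{v_iv_{i+1}}$ are already known, so this factor is determined. The number of choices for $t_{v_iv_{i+1}}$ is then at most the order of the centraliser of $f_{v_{i+1}}$.
\end{itemize}
For $v\ne v_1$, the size of the conjugacy class of $f_v$ and the order of its centraliser multiply to $n!$. The class of $f_{v_1}$ has size $\preceq n^{|f_{v_1}|}$. So the number of assignments is $\preceq n^E$, where
\[
E=\ell n+|f_{v_1}|-\tfrac17\sum_{vu\text{ off the path}}d_{vu}+\Delta.
\]
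This holds for every ordering. For a random ordering, $|f_{v_1}|$ has mean $H/m$, and each edge is on the path with probability at most $2/m$. By \eqref{eq:H}, some ordering therefore has
\[
E\le\ell n+\frac H{32}-\frac{15}{112}\,d+\Delta\le\ell n-\frac H{28}+\frac32\Delta\le\ell n-\frac{|\mu|+|\lambda|}{56}+2\Delta.
\]
This proves condition (2) with $\kappa_W=2$.
\end{proof}

\subsection{Stronger clamps}

Let $W$ be a $3$-manifold bounded by a torus with basis $\mu,\lambda$. Take the product of a circle with a disk with $K$ holes, and glue a copy $W_j$ of $W$ to each inner boundary torus, matching $\mu_j$ with the circle and $\lambda_j$ with the boundary of the hole. We call the result the \emph{$K$-fold sum of $W$ along $\mu$}. For knot exteriors this is the usual connected sum of knots. Its group is the free product of the groups $\pi_1W_j$ modulo the relators $\mu_1^{-1}\mu_j$, and its boundary has basis $\mu'=\mu_1$, $\lambda'=\lambda_1\cdots\lambda_K$.

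\begin{proof}[Proof of Proposition~\ref{prop:clamp}]
Every assignment for the $K$-fold sum satisfies
\[
Ka|\mu'|+b|\lambda'|\le\sum_j\big(a|\mu_j|+b|\lambda_j|\big)+a\sum_j|\mu_1^{-1}\mu_j|.
\]
It follows that the $K$-fold sum along $\mu$ of an $(a,b)$-clamp of rank $\ell$ is a $(Ka,b)$-clamp of rank $K\ell$, with constant $\max(\kappa_W,a)$. To obtain an $(a,a)$-clamp, take $K=56a$ and apply this operation to the clamp of Lemma~\ref{lem:first}, first along $\mu$ and then along $\lambda'$.
\end{proof}

\section{Closed $3$-manifolds}\label{sec:closed}

Clamps already give a version of Theorem~\ref{thm:universal} in which the manifold need not be hyperbolic.

\begin{proposition}\label{prop:closed}
From a finite presentation $P$ of a group $G$ and $\kappa\in\NN$, one can compute a closed $3$-manifold $N$, a presentation $P_N$ of $\pi_1N$ and integers $\ell,\kappa_N\ge1$, such that $\pi_1N$ maps onto $G*F_\ell$ and
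\[
h_n(P_N,\kappa_N)\preceq n^{\ell n}\,h_n(P,\kappa).
\]
\end{proposition}

\begin{proof}
We may assume that $P$ has at least one relator. Take a connected sum of copies of $S^1\times S^2$, one for each generator, and a link in it whose components represent the relators. Let $E$ be the exterior of the link. Choose a presentation $P_E$ of $\pi_1E$, and words $m_i,l_i$ for a meridian and a longitude of each component. Adding all the $m_i$ and $l_i$ to the relators of $P_E$ gives a presentation $P'$ of $G$. Lemma~\ref{lem:change} provides $a\in\NN$ with $h_n(P',a)\preceq h_n(P,\kappa)$.

Form $N$ by gluing a copy $W_i$ of an $(a,a)$-clamp to each boundary torus, matching $\mu_i$ with $m_i$ and $\lambda_i$ with $l_i$. The presentation $P_N$ is the union of $P_E$ and the $P_{W_i}$, with the extra relators $m_i^{-1}\mu_i$ and $l_i^{-1}\lambda_i$. Let $\ell$ be the sum of the ranks of the clamps. The epimorphism $\pi_1E\to G$ and the free quotients of the clamps kill all the gluing tori, so they combine to an epimorphism $\pi_1N\to G*F_\ell$. If $\kappa_N\ge\max(a,\kappa_W)$, the triangle inequality gives
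\[
-\kappa_N\df_{P_N}\le-a\df_{P'}+\sum_i\big(a|\mu_i|+a|\lambda_i|-\kappa_W\df_{P_{W_i}}\big).
\]
The first term on the right and the summands depend on disjoint sets of generators. Hence $h_n(P_N,\kappa_N)\preceq n^{\ell n}h_n(P',a)$.
\end{proof}

\section{The hyperbolic case}\label{sec:hyperbolic}

The goal of this section is the following theorem, from which the Main Theorem follows at once.

\begin{theorem}\label{thm:universal}
There is an algorithm which, given a finite presentation $P$ of a group $G$, a number $\kappa\in\NN$ and a rational $\eps>0$, returns a closed orientable hyperbolic $3$-manifold $M$ and an integer $c$ such that, for all large $n$,
\[
n^{(c-\eps)n}\,h_n(G)\ \le\ e_n(M)\ \le\ n^{(c+\eps)n}\,h_n(P,\kappa).
\]
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Apply Proposition~\ref{prop:groups} with $k+2$ in place of $k$, obtaining $P$, $\kappa$ and an integer $c_1$. Then apply Theorem~\ref{thm:universal} with $\eps=1$, obtaining $M$ and an integer $c_2$. The manifold $M$ and the integer $c=c_1+c_2+1$ have the stated properties.
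\end{proof}

\subsection{Books}

Let $N$ be a closed $3$-manifold. Remove an open ball from $N$. Then remove open neighbourhoods of two disjoint properly embedded arcs, each homotopic relative to its endpoints into the boundary sphere. Call the result $U$. Its boundary has genus two, and $N$ is the union of $U$ and a handlebody whose group maps trivially to $\pi_1N$. If $w_1,w_2\subset\partial U$ are the meridians of the arcs, then
\[
\pi_1N=\pi_1U/\langle\!\langle w_1,w_2\rangle\!\rangle.
\]

We say that $U$ is \emph{excellent} if it is irreducible, has incompressible boundary, and contains no essential annulus or torus. Myers \cite[Theorem 1.1]{Myers} proved that a compact proper $1$-manifold in a compact orientable $3$-manifold, meeting every boundary sphere in at least two points, is homotopic relative to its boundary to one with excellent exterior. So the arcs can be chosen to make $U$ excellent.

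A \emph{page} is a genus two handlebody $Y$ with a simple closed curve $w\subset\partial Y$ that represents a non-trivial commutator in $\pi_1Y=F_2$. Such an element is not a proper power \cite{Sch}. It also lies in no proper free factor, since proper free factors of $F_2$ inject into the abelianisation.

Given $U$, a page and $K\ge1$, we build a \emph{book} $X$ as follows. For $i=1,2$, take a solid torus with $K+1$ disjoint longitudinal annuli on its boundary. Glue one annulus to a neighbourhood of $w_i$ in $\partial U$. Glue the others to neighbourhoods of the curves $w_{ij}$ in $K$ copies $(Y_{ij},w_{ij})$ of the page. Then $\pi_1X$ is the free product of $\pi_1U$ and the $2K$ groups $\pi_1Y_{ij}$, modulo the relations $w_{ij}=w_i$.

\begin{lemma}\label{lem:book}
Suppose that $U$ is excellent. Then $X$ is irreducible and is not an $I$-bundle, its boundary components are incompressible of genus at least two, and $\pi_1X$ does not contain $\ZZ^2$.
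\end{lemma}

\begin{proof}
The pieces are irreducible and the gluing annuli are incompressible, so $X$ is irreducible. Each boundary component is a union of annuli and at least one surface of negative Euler characteristic.

Suppose that $\partial X$ has a compressing disk, and take one that meets the gluing annuli minimally. By the usual innermost circle and outermost arc arguments, the intersection consists of spanning arcs of the annuli. If it is non-empty, an outermost subdisk lies in one piece, and its boundary crosses one annulus once and misses the others. This cannot happen in $U$, whose boundary is incompressible. It cannot happen in a solid torus, where there are at least two parallel annuli, nor in a page, where it would make $w$ primitive. So the disk lies in one piece. But no piece has an essential disk missing its annuli, which is a contradiction.

The closed surface group $\pi_1(\partial U)$ has infinite index in $\pi_1X$, so $X$ is not an $I$-bundle.

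By Thurston's hyperbolisation theorem \cite{Thurston}, $U$ is hyperbolic with totally geodesic boundary. Hence $\langle w_1\rangle$ and $\langle w_2\rangle$ form a malnormal family in $\pi_1U$. Likewise $\langle w\rangle$ is malnormal in $\pi_1Y$. In the Bass--Serre tree of the decomposition, the fixed set of a non-trivial element therefore has diameter at most two. A copy of $\ZZ^2$ cannot act freely on a tree, so it would preserve a non-empty bounded set and fix a vertex. No vertex group contains $\ZZ^2$.
\end{proof}

\subsection{Attaching handlebodies}

We write $\tau_\gamma$ for the Dehn twist about $\gamma$ and $\PML$ for the space of projective measured laminations \cite{FLP}. A \emph{meridian} of a handlebody is an essential curve on its boundary that bounds a disk. We call a point of $\PML$ \emph{generic} for a handlebody if it is the attracting lamination of a pseudo-Anosov map and is not a limit of meridians.

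It is well known that sufficiently complicated gluings are hyperbolic; see \cite{Hempel,Lackenby}. We need a version that allows essential annuli and restricts the gluing map. Its first step is an argument of Kobayashi \cite{Kobayashi}.

\begin{proposition}\label{prop:cap}
Let $X$ be a book with $U$ excellent. For each component $\Sigma$ of $\partial X$, let $H_\Sigma$ be a handlebody bounded by $\Sigma$. Let $\mathcal K_\Sigma$ be a set of essential simple closed curves on $\Sigma$ whose closure in $\PML$ contains a generic lamination. Then there are curves $\delta_\Sigma\in\mathcal K_\Sigma$ and $q\in\NN$ such that attaching each $H_\Sigma$ to $X$ by $\tau_{\delta_\Sigma}^q$ gives a closed hyperbolic manifold.
\end{proposition}

\begin{proof}
Since $X$ is not an $I$-bundle, its characteristic submanifold \cite{JS} does not contain $\Sigma$. So there is an essential curve on $\Sigma$ that can be isotoped off every essential annulus of $X$. Let $\mathcal B$ consist of this curve and all the meridians of $H_\Sigma$.

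Let $\delta_j\in\mathcal K_\Sigma$ converge to a generic lamination $\Lambda$. We claim that, for large $j$, no essential curve has intersection number zero both with $\delta_j$ and with a member of $\mathcal B$. Otherwise we pass to limits and find laminations $\Lambda'$ and $\Lambda''\in\overline{\mathcal B}$ with $i(\Lambda,\Lambda')=i(\Lambda',\Lambda'')=0$. As $\Lambda$ is filling and uniquely ergodic, this forces $\Lambda=\Lambda'=\Lambda''$, a contradiction.

Take $\delta_\Sigma=\delta_j$ with $j$ large. An essential annulus in a handlebody is disjoint from some meridian, obtained by boundary compression. Hence an essential curve on $\Sigma$ that misses $\delta_\Sigma$ neither bounds a disk nor lies in the boundary of an essential annulus, on either side of $\Sigma$.

Let $E$ be the exterior of the link $\bigcup\delta_\Sigma$ in $X\cup\bigcup H_\Sigma$, and let $F=E\cap\partial X$. Then $F$ is incompressible and cuts $E$ into copies of $X$ and the $H_\Sigma$. So $E$ is irreducible.

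Isotope an incompressible torus in $E$ to meet $F$ minimally. It does meet $F$, since the groups of the pieces do not contain $\ZZ^2$. So $F$ cuts it into incompressible annuli. Each of these is parallel, in $X$ or in a handlebody, to an annulus in some $\Sigma$. By minimality the latter annulus has core $\delta_\Sigma$. The torus can therefore be isotoped into a collar of $\partial E$, and it is boundary parallel.

Finally, $\pi_1E$ contains $\pi_1X$, and hence a closed surface group of genus at least two. Since $E$ has boundary, it is not Seifert fibred. By Thurston's theorems \cite{Thurston}, $E$ is hyperbolic, and so are all its Dehn fillings that avoid finitely many slopes on each cusp. Regluing by the twists $\tau_{\delta_\Sigma}^q$ is such a filling when $q$ is large.
\end{proof}

The next lemma supplies generic laminations. The proof is the standard wave argument; compare \cite{Masur}.

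\begin{lemma}\label{lem:generic}
Let $H$ be a handlebody of genus $g\ge2$. Suppose that $\partial H$ is a planar surface with $g$ once-punctured tori attached, and that the $i$-th torus contains a meridian $m_i$ and a curve $u_i$ crossing $m_i$ once. Let $p\ge2$. Then there are a simple closed curve $\gamma$ in the normal closure of the curves $\gamma_i=\tau_{u_i}^p(m_i)$ in $\pi_1(\partial H)$, and an integer $j$, such that the images of the meridians under $\tau_\gamma^j$ accumulate on a generic lamination.
\end{lemma}

\begin{proof}
Join a point of the planar surface to each $\gamma_i$ by an arc missing all the $m_i$, so that the arcs form a star meeting the $\gamma_i$ only at its tips. A regular neighbourhood of the star and the $\gamma_i$ is planar. It has one boundary curve parallel to each $\gamma_i$, and we let $\gamma$ be the remaining one. After renumbering, $\gamma$ crosses $m_1$ exactly $p$ times in one direction, then does the same with $m_2$, and so on.

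Cut $\partial H$ along the $m_i$, obtaining a planar surface with boundary circles $m_i^\pm$. For a suitable choice of signs, the arcs of $\gamma$ join $m_i^+$ to $m_i^-$ and to $m_{i+1}^-$, with indices modulo $g$. So they link the $2g$ circles in a cycle. No arc returns to the circle where it started, so $\gamma$ meets the $m_i$ minimally.

Suppose that meridians converge to $\gamma$ in $\PML$. Using geodesic representatives, we find a meridian $m$ which meets the $m_i$ minimally and contains a parallel copy of every arc of $\gamma$. The word read along $m$ is trivial in $\pi_1H$, so some arc of $m$ has both ends on the same circle. By minimality, this arc separates the other $2g-1$ circles into two non-empty sets. But those circles are linked in a path by other arcs of $m$. This contradiction shows that $\gamma$ is not a limit of meridians.

Some pseudo-Anosov map of $\partial H$ extends over $H$ \cite{FL}, and its attracting lamination $\Lambda_0$ is a limit of meridians. Since $\tau_\gamma^j(\Lambda_0)\to\gamma$, the lamination $\tau_\gamma^j(\Lambda_0)$ is generic for large $j$.
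\end{proof}

\subsection{A page that penalises branching}

Let $S$ be a once-punctured torus with simple closed curves $a,t$ crossing once. Take a solid torus with core $x$, and an annulus on its boundary winding twice around the core. Glue this annulus to a neighbourhood of $a\times\{1\}$ in $S\times[0,1]$. Since $a$ is primitive, the result $Y$ is a handlebody, and its group is free on $x$ and $t$. The curve $w=\partial S\times\{1/2\}$ represents $[x^2,t]$, so $(Y,w)$ is a page.

The curve $w$ cuts $\partial Y$ into two once-punctured tori. In the lower one, $a$ and $t$ cross once. In the upper one, the gluing annulus has been replaced by the complementary annulus of the solid torus. The core of that annulus represents $x^2$. Rerouting $t$ across it gives a curve which crosses the core once and represents $x^jt$ for some $j$. Now let $p\ge5$, and consider the triangle group
\[
\Gamma_p=\langle x,t\mid x^2,\ t^p,\ (xt)^p\rangle.
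\]
We have shown that \emph{each of the two punctured tori contains curves $m,u$ crossing once, such that $m$ and $u^p$ are trivial in $\Gamma_p$}.

Liebeck and Shalev \cite{LSh} proved that $h_n(\Gamma)=(n!)^{1-\chi(\Gamma)+o(1)}$ for every Fuchsian group $\Gamma$ of finite covolume. In particular,
\begin{equation}\label{eq:triangle}
h_n(\Gamma_p)=n^{(3/2-2/p+o(1))n}.
\end{equation}

\begin{lemma}\label{lem:page}
For $\pi\in\sym_n$, the number of pairs $(x,t)$ with $[x^2,t]=\pi$ is $\preceq n^{3n/2-|\pi|/8}$.
\end{lemma}

\begin{proof}
Any solution has $|x^2|\ge|\pi|/2$. Fix the conjugacy class of $x$. Once $x$ is chosen, $t$ is determined up to the centraliser of $x^2$. By Lemma~\ref{lem:basic}, the number of solutions is $\preceq n^{n-\cyc(x)+\cyc(x^2)}$. The difference $\cyc(x^2)-\cyc(x)$ is the number of cycles of $x$ of even length. This is at most $\frac12(n-|x^2|)+\frac14|x^2|\le\frac n2-\frac18|\pi|$.
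\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $N$ and $\ell$ be given by Proposition~\ref{prop:closed}, and choose an excellent $U\subset N$. Let $P'$ be a presentation of $\pi_1U$ with $w_1$ and $w_2$ added as relators. It presents $\pi_1N$, so Lemma~\ref{lem:change} provides $\kappa'\in\NN$ with $h_n(P',\kappa')\preceq n^{\ell n}h_n(P,\kappa)$. Put $K=8\kappa'$ and $c=3K+\ell-1$, and choose $p\ge5$ with $4K/p<\eps$. Let $X$ be the book built from $U$, $K$ and the page above. Since $[x^2,t]$ is trivial in $\Gamma_p$, there is a natural epimorphism
\[
\varphi\colon\pi_1X\longrightarrow\pi_1N*\Gamma_p^{*2K}.
\]

Each component $\Sigma$ of $\partial X$ is an annulus or a four-holed sphere with once-punctured tori from the pages attached. In the $i$-th torus choose curves $m_i,u_i$ crossing once, such that $\varphi$ kills $m_i$ and $u_i^p$. Let $H_\Sigma$ be the handlebody in which the $m_i$ bound disks, and let $\mathcal K_\Sigma$ be the set of essential simple closed curves on $\Sigma$ killed by $\varphi$.

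The set $\mathcal K_\Sigma$ contains all the meridians and the curves $\tau_{u_i}^p(m_i)$. Hence it contains the curve $\gamma$ of Lemma~\ref{lem:generic}. It is also invariant under twists about its own members. So its closure contains a generic lamination, and Proposition~\ref{prop:cap} gives a closed hyperbolic manifold $M$. The meridians of the reglued handlebodies still lie in the sets $\mathcal K_\Sigma$. We therefore have epimorphisms
\[
\pi_1X\longrightarrow\pi_1M\longrightarrow G*F_\ell*\Gamma_p^{*2K}.
\]

For the upper bound we sum over the actions of $\pi_1U$ and apply Lemma~\ref{lem:page} to every page:
\[
h_n(\pi_1M)\le h_n(\pi_1X)\preceq\sum_{\pi_1U\to\sym_n}n^{3Kn-\kappa'(|w_1|+|w_2|)}\le n^{3Kn}h_n(P',\kappa').
\]
Dividing by $(n-1)!$ gives $e_n(M)\preceq n^{cn}h_n(P,\kappa)$.

For the lower bound we count the actions of the free product in which the first generator of $F_\ell$ is an $n$-cycle. These are transitive, so
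\[
s_n(\pi_1M)\ge h_n(G)\,(n!)^{\ell-1}\,h_n(\Gamma_p)^{2K}.
\]
By \eqref{eq:triangle} and Lemma~\ref{lem:mostow}, we get $e_n(M)\ge n^{(c-4K/p-o(1))n}h_n(G)$.

It remains to find $M$ effectively. Excellence of $U$ and Proposition~\ref{prop:cap} were used only to ensure that $M$ is hyperbolic. The estimates hold for any choice of arcs, of curves $\delta_\Sigma\in\mathcal K_\Sigma$ and of $q$ that yields a hyperbolic manifold. These choices can be enumerated, since the only conditions on them are that certain words are trivial in given finitely presented groups. Hyperbolicity of a closed $3$-manifold is decidable \cite{Manning,AFW}. The algorithm runs through the choices until it meets a hyperbolic manifold, and we have shown that it will.
\end{proof}

\section{Betti numbers}\label{sec:betti}

In this last section, dimensions of spaces of cocycles take the place of numbers of permutations.

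\begin{theorem}\label{thm:betti}
There is an algorithm which, given a Turing machine $T$ and $k\in\NN$, returns a closed orientable hyperbolic $3$-manifold $M$ such that:
\begin{enumerate}
\item if $T$ does not halt, then every cover $\widehat M$ of finite degree $n$ has $b_1(\widehat M)\le n\,b_1(M)$;
\item if $T$ halts, then some cover $\widehat M$ of finite degree $n$ has $b_1(\widehat M)> n\,(b_1(M)+k)$.
\end{enumerate}
\end{theorem}

\subsection{Cocycles}

An assignment $\sigma$ for $P=\langle S\mid R\rangle$ makes $\QQ^n$ a module over $F(S)$. A \emph{cocycle} is a map $\theta\colon F(S)\to\QQ^n$ with $\theta(uv)=\theta(u)+u\theta(v)$. Its values on $S$ can be chosen freely. Let $Z_P(\sigma)$ be the space of cocycles that vanish on $R$, and let $z_P(\sigma)$ be its dimension.

A relator of the form $u^{-1}v$ imposes the equation $\theta(u)=\theta(v)$. We write commutation relators as $(yx)^{-1}xy$, so that they impose
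\begin{equation}\label{eq:comm}
(x-1)\theta(y)=(y-1)\theta(x).
\end{equation}
The operator $x-1$ has rank $n-\cyc(x)\ge|x|/2$, with equality when $x^2=1$.

If $P$ presents $\pi_1N$ and $\sigma$ has defect $0$, then $Z_P(\sigma)=Z^1(\pi_1N;\QQ^n)$, and we write $z_N(\sigma)$ for its dimension. This number is additive over orbits. For a transitive action with associated cover $\widehat N$, Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
z_N(\sigma)=b_1(\widehat N)+n-1.
\end{equation}

\begin{lemma}\label{lem:change2}
Given a comparison of length $L$ between $P$ and $P'$, every assignment $\sigma'$ for $P'$ satisfies
\[
z_{P'}(\sigma')\le z_P(\sigma'\phi)+L\df_{P'}(\sigma'),\qquad\df_P(\sigma'\phi)\le L\df_{P'}(\sigma').
\]
\end{lemma}

\begin{proof}
The second inequality was noted in Lemma~\ref{lem:change}. Let $\theta\in Z_{P'}(\sigma')$, and let $u=gr^{\pm1}g^{-1}$ with $r\in R'$. Then $\theta(u)=(1-u)\theta(g)$ lies in a fixed space of dimension at most $|r|$. So the cocycles that vanish on all the factors in the comparison form a subspace of codimension at most $L\df_{P'}(\sigma')$. On this subspace $\theta(\phi(r))=0$ for $r\in R$, and $\theta(s)=\theta(\phi\psi(s))$ for $s\in S'$. Hence $\theta\mapsto\theta\phi$ embeds it in $Z_P(\sigma'\phi)$.
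\end{proof}

\subsection{Linear clamps}

Start with the product of a once-punctured torus and a circle. Its group is $\langle x,y\rangle\times\langle s\rangle$, and its boundary has basis $[x,y]$, $s$. Take the $K$-fold sum along $[x,y]$, and then the $K$-fold sum along the other basis curve. Call the result $W$.

The presentation $P_W$ has generators $x_{ij},y_{ij},s_{ij}$ for $1\le i,j\le K$. Put $\mu_{ij}=[x_{ij},y_{ij}]$ and $\lambda_i=s_{i1}\cdots s_{iK}$. The relators are $\mu_{i1}^{-1}\mu_{ij}$ and $\lambda_1^{-1}\lambda_i$, together with those saying that $s_{ij}$ commutes with $x_{ij}$ and $y_{ij}$. The boundary has basis $\mu=\mu_{11}\cdots\mu_{K1}$, $\lambda=\lambda_1$. In $H_1(W;\QQ)$ we have $\mu=0$ and $\lambda\ne0$. Moreover $b_1(W)=\ell+1$, where $\ell=3K^2-K$.

\begin{lemma}\label{lem:linear}
Let $a\in\NN$ and $K=36a$. For an assignment $\sigma$, let $z^0$ be the dimension of the kernel of $\theta\mapsto\theta(\lambda)$ on $Z_{P_W}(\sigma)$, and let $\nu$ be the rank of $\theta\mapsto\theta(\mu)$ on $Z_{P_W}(\sigma)$. Then
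\[
z^0+a\big(|\mu|+|\lambda|+\nu\big)\le\ell n+\df_{P_W}(\sigma).
\]
\end{lemma}

\begin{proof}
Put $d_{ij}=|x_{ij}|+|y_{ij}|+|s_{ij}|$ and $d=\sum d_{ij}$, and let $\Delta$ be the defect. By \eqref{eq:comm}, the two commutation relators with index $ij$ impose at least $d_{ij}/6$ independent conditions on the values of $\theta$ at $x_{ij},y_{ij},s_{ij}$.

If $\theta(\lambda)=0$, then $\theta(\lambda_i)=0$ for all $i$. For each $i$, choose $j$ with $d_{ij}$ minimal. Then $\theta(s_{ij})$ is determined by the other $\theta(s_{ij'})$. So the values of $\theta$ on the $i$-th row range over a space of dimension at most
\[
2n+\sum_{j'\ne j}\big(3n-d_{ij'}/6\big)\le(3K-1)n-\tfrac1{12}\sum_{j'}d_{ij'}.
\]
Hence $z^0\le\ell n-d/12$.

The permutation $\mu_{ij}$ and the vector $\theta(\mu_{ij})=\theta(\mu_{i1})$ are both supported on the points moved by $x_{ij}$ or $y_{ij}$. Averaging over $j$ and summing over $i$ gives $K|\mu|\le d+\Delta$ and $K\nu\le d$. Similarly $K|\lambda|\le\sum_i|\lambda_i|+\Delta\le d+\Delta$. Thus $a(|\mu|+|\lambda|+\nu)\le d/12+\Delta$.
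\end{proof}

\begin{proposition}\label{prop:closed2}
From $T$ and $k\in\NN$ one can compute a closed $3$-manifold $N$, a presentation $P_N$ of $\pi_1N$ and $a\in\NN$ with the following properties. If $T$ does not halt, then $z_{P_N}\le b_1(N)n+a\df_{P_N}$ for all assignments. If $T$ halts, then some action of $\pi_1N$ of degree $n\ge1$ has $z_N\ge(b_1(N)+k+1)n$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:test} with $q=k+1$. Let $N_0$ be the connected sum of one $S^1\times S^2$ for each generator of $P_0$, two copies of $\mathbb{RP}^3$ for each $i\in I_+$, and one $3$-torus for each $i\in I_-$. Let $P_1$ be the standard presentation of $\pi_1N_0$. In each summand with index $i$, choose one standard generator $x$. Let $R_1$ consist of the relators of $P_0$ and all the words $w_i^{-1}x$.

An $\mathbb{RP}^3$ summand contributes $\dim\ker(1+x)\le|x|/2$ to $z_{P_1}$. By \eqref{eq:comm}, a $3$-torus contributes at most $3n-|x|$. Equality holds in both cases if $x^2=1$ and the other generators of the summand act trivially. Therefore
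\begin{equation}\label{eq:N0}
z_{P_1}\le b_1(N_0)n+\Phi+\sum_{r\in R_1}|r|.
\end{equation}
Moreover, if $T$ halts, there is an action of $\pi_1N_0$ which kills $R_1$ and has $z_{N_0}\ge(b_1(N_0)+k+1)n$.

Let $E$ be the exterior of a link in $N_0$ with $s$ components representing $R_1$. Choose a presentation $P_E$, meridians $m_i$ and longitudes $l_i$. Let $P'$ be $P_E$ with the $m_i$ added as relators, so that $P'$ presents $\pi_1N_0$. Take a comparison between $P_1$ and $P'$ inducing the natural isomorphism, and express each word of $\phi(R_1)$ as a product of conjugates of the $l_i^{\pm1}$ and of relators of $P'$ and their inverses. By Lemmas~\ref{lem:test} and~\ref{lem:change2} and by \eqref{eq:N0}, we can compute $a\ge1$ such that, if $T$ does not halt,
\begin{equation}\label{eq:E}
z_{P'}\le b_1(N_0)n+a\Big(\df_{P_E}+\sum_i\big(|m_i|+|l_i|\big)\Big).
\end{equation}

Form $N$ and $P_N$ as in Proposition~\ref{prop:closed}, using copies $W_i$ of the manifold in Lemma~\ref{lem:linear}. An action of $\pi_1N_0$ that kills $R_1$ gives an action of $\pi_1N$ which is trivial on each $\pi_1W_i$. Cocycles on $\pi_1W_i$ are then homomorphisms. They vanish on $\mu_i$, and each value on $\lambda_i$ is taken on an affine space of dimension $\ell n$. Hence $z_N=z_{N_0}+s\ell n$. Taking $n=1$ gives $b_1(N)=b_1(N_0)+s\ell$, and the halting case follows.

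For an arbitrary assignment, restrict the cocycles in $Z_{P_N}$ to the generators of $P_E$. The kernel of the restriction has dimension at most $\sum z_i^0$. On its image, $\theta(m_i)$ lies in a space of dimension $\nu_i$. So $z_{P_N}\le z_{P'}+\sum_i(z^0_i+\nu_i)$. If $T$ does not halt, we combine this with \eqref{eq:E}, Lemma~\ref{lem:linear} and the inequalities $|m_i|\le|\mu_i|+|m_i^{-1}\mu_i|$ and $|l_i|\le|\lambda_i|+|l_i^{-1}\lambda_i|$. The result is $z_{P_N}\le b_1(N)n+a\df_{P_N}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:betti}}

We use a different page. Let $S$ be a once-punctured torus, let $Y=S\times[0,1]$, and let $\beta=\partial S\times\{1/2\}$. Two disjoint arcs that cut $S$ into a disk give two meridians of $Y$. Let $w$ and $w'$ be their images under $\tau_\beta$. Each meridian crosses $\beta$ twice, in opposite directions. So, up to conjugacy, $w$ and $w'$ represent commutators $[g,\beta^{\pm1}]$, where $g$ is the corresponding arc closed up along $\partial S$. These commutators are non-trivial. Thus $(Y,w)$ is a page, and $w\cup w'$ does not separate $\partial Y$.

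Let $N$ be given by Proposition~\ref{prop:closed2}, and choose an excellent $U\subset N$. Let $P'$ be a presentation of $\pi_1U$ with $w_1$ and $w_2$ added as relators. By Lemma~\ref{lem:change2} we can compute $a'\in\NN$ such that, if $T$ does not halt,
\begin{equation}\label{eq:U}
z_{P'}\le b_1(N)n+a'\df_{P'}.
\end{equation}

Let $X$ be the book with $K=2a'+1$. Its boundary is connected, of genus $2K+2$. The copies of $w'$ in the pages, together with one curve parallel to each $w_i$, cut $\partial X$ into a connected planar surface. Let $H$ be the handlebody in which these curves bound disks. Generic laminations exist by Lemma~\ref{lem:generic}. Separating curves are dense in $\PML$, since the mapping class group acts minimally on it \cite{FLP}. By Proposition~\ref{prop:cap}, we obtain a hyperbolic manifold $M$ by attaching $H$ to $X$ with a power of a twist about a separating curve. As in Section~\ref{sec:hyperbolic}, excellence plays no further role, and such an $M$ can be found by searching through all the choices.

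Killing the pages gives an epimorphism $\pi_1X\to\pi_1N$. It is induced by a map $X\to N$ that takes $\partial X$ into the handlebody complementary to $U$, so it kills $\pi_1(\partial X)$. Every action of $\pi_1N$ therefore gives actions of $\pi_1X$ and $\pi_1M$ in which $\partial X$ and the pages act trivially. For such an action, a cocycle on $\pi_1X$ restricts to a homomorphism on each page. So it vanishes on $w_1$, $w_2$ and the copies of $w'$, and $z_X=z_N+4Kn$. Its restriction to $\partial X$ factors through $H_1(\partial X)$, on which the twist acts trivially. Hence it vanishes on the new meridians and descends to $\pi_1M$. We conclude that
\[
z_M=z_N+4Kn,\qquad\text{and in particular}\qquad b_1(M)=b_1(N)+4K.
\]
If $T$ halts, some action of $\pi_1M$ thus has $z_M\ge(b_1(M)+k+1)n$. The same inequality holds for one of its orbits, and \eqref{eq:shapiro} gives (2).

Suppose that $T$ does not halt, and consider any action of $\pi_1M$. The cocycles of a page form a space of dimension $2n$. Let $\rho_i$ be the least rank of $\theta\mapsto\theta(w_{ij})$ on these spaces, as $j$ varies. The coboundaries show that $\rho_i\ge|w_i|/2$. Now restrict cocycles from $\pi_1X$ to $\pi_1U$. The kernel has dimension at most $4Kn-K(\rho_1+\rho_2)$, and the image has dimension at most $z_{P'}+\rho_1+\rho_2$. Since $\df_{P'}=|w_1|+|w_2|\le2(\rho_1+\rho_2)$, inequality \eqref{eq:U} gives
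\[
z_M\le z_X\le b_1(N)n+4Kn+(2a'+1-K)(\rho_1+\rho_2)=b_1(M)n.
\]
By \eqref{eq:shapiro}, this proves (1). \qed

\end{document}
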